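\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{hyperref}

\newtheorem{teor}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{rk}[teor]{Remark}
\newtheorem{example}[teor]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\w}{\omega}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\tHam}{\widetilde{\operatorname{Ham}}}
\newcommand{\bHam}{\overline{\operatorname{Ham}}}
\newcommand{\Cal}{\operatorname{Cal}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cG}{\mathcal G}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Calabi quasimorphisms and complex hyperbolic actions]
{Calabi quasimorphisms and complex hyperbolic actions of area-preserving homeomorphisms}
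\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the group of orientation- and area-preserving
homeomorphisms of the two-sphere acts continuously, faithfully and
irreducibly on the infinite dimensional complex hyperbolic space.
More generally, we embed the group of Hamiltonian homeomorphisms of
any closed surface in $PU(p,\infty)$ for all large $p$. The rotation
numbers of these actions give Calabi quasimorphisms without Floer
theory or quantum homology. As an application we solve the Burnside
problem for area-preserving homeomorphisms of the sphere.
\end{abstract}
\maketitle

\section{Introduction}

A real function $\mu$ on a group $G$ is called a quasimorphism when
its \textit{defect}
$$
\sup_{g,h\in G}|\mu(gh)-\mu(g)-\mu(h)|
$$
is finite, and it is called homogeneous when it is additive on every
cyclic subgroup.

By Banyaga's theorem \cite{banyaga}, the group $\tHam(M,\w)$ of a
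closed symplectic manifold has no nonzero homomorphism to $\R$. Entov
and Polterovich \cite{calabi} discovered that the Calabi
homomorphisms of the displaceable subsets of $M$ can nevertheless be
glued into a homogeneous quasimorphism. Their method applies when the
quantum homology of $M$ has a field summand (see e.g. Entov's survey
\cite{entov}), and Caviedes Castro \cite{castro} verified this
hypothesis for all monotone coadjoint orbits of compact Lie groups.

The quasimorphisms of Lie groups have a geometric source: they are
rotation numbers of actions on Hermitian symmetric spaces (Guichardet
and Wigner \cite{gw}, Barge and Ghys \cite{bg}). No such source has
been available for the Calabi quasimorphisms of coadjoint orbits,
even for the smallest one, the sphere $S^2$. Py \cite{py} gave
elementary constructions on surfaces of positive genus, but the
constructions on $S^2$ that we know of depend on Floer theory or on
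generating functions (Ben Simon \cite{bensimon}). Shelukhin
\cite{shelukhin} obtained a quasimorphism from the action on the
space of compatible almost complex structures. That quasimorphism is
not Calabi, and that action is defined through derivatives.

In this paper we find the missing action. Let $\Sigma$ be a closed
surface of genus $\mathsf g$, and scale its area form so that the
total area is a positive integer $k$. Let $L$ be a prequantum line
bundle. We show that on the space of \textit{closed $L$-valued
one-forms} the intersection form
$$
\la\alpha,\beta\ra=i\int_\Sigma\alpha\wedge\bar\beta
$$
has signature $(p,\infty)$, where $p=k+\mathsf g-1$. Hamiltonian
diffeomorphisms act projectively on this space. Although they act on
one-forms through their derivatives, the action turns out to be
continuous in the uniform topology. Our main result, Theorem
\ref{main}, states that for $p\geq1$ it extends to a continuous,
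injective and irreducible representation
$$
\rho_k:\bHam(\Sigma,\w)\to PU(p,\infty)
$$
of the group of Hamiltonian \textit{homeomorphisms}. For the sphere
this is the group of all orientation- and area-preserving
homeomorphisms, and $\rho_2$ is an isometric action of it on the
complex hyperbolic space $\mathbb H^\infty_{\C}$. The rotation number
of $\rho_2$ is, up to a factor, a Calabi quasimorphism on every
closed surface (Theorem \ref{quasi}).

The construction is a continuous version of the pseudo-unitary
representations of braid groups on the cohomology of flat line
bundles (Deligne and Mostow \cite{dm}, Thurston \cite{thurston},
McMullen \cite{mcmullen}): the curvature that they concentrate at
finitely many points is here spread over the surface. Gambaudo and
Ghys \cite{gg} obtained quasimorphisms from braids in a different
way, by averaging signatures. The result is analogous to the action
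of the Cremona group on an infinite dimensional real hyperbolic space
(see Cantat \cite{cantat}). Actions of groups of surface
homeomorphisms on Gromov hyperbolic graphs were introduced by Bowden,
Hensel and Webb \cite{bhw}.

In the last section we exploit the fact that our actions are linear.
The Burnside problem for a group asks whether a finitely generated
subgroup is finite when all its elements have finite order. Hurtado,
Kocsard and Rodr\'iguez Hertz \cite{hkr} proved this for groups of
area-preserving \textit{diffeomorphisms} of $S^2$ of \textit{bounded
exponent}. Conejeros \cite{conejeros} proved it for groups of
area-preserving homeomorphisms of bounded exponent that contain an
element of even order. We remove all these restrictions: every
periodic group of orientation- and area-preserving homeomorphisms of
$S^2$ is isomorphic to a subgroup of $SO(3)$, and it is finite if it
is finitely generated (Theorem \ref{burnside}). We also show that
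every finitely generated amenable group of Hamiltonian homeomorphisms
of a closed surface is residually finite (Theorem \ref{amenable}).

\section{Pontryagin spaces and rotation numbers}

In this section we collect the linear algebra that we need. For
background see Bogn\'ar \cite[Chapter IX]{bognar} and Duchesne
\cite{duchesne}.

A \textbf{Pontryagin space of index $p$} is a complex Hilbert space
$\Pi$ with a subspace $V$ of finite dimension $p$ and the Hermitian
form $\la x,y\ra=(Jx,y)$, where $J=2P-1$ and $P$ is the orthogonal
projection onto $V$. Thus
\begin{equation}\label{norm}
\|x\|^2=2\|Px\|^2-\la x,x\ra .
\end{equation}
From now on, the words orthogonal, positive, nonnegative, negative
and isotropic refer to $\la\cdot\,,\cdot\ra$. We use three standard
facts.

\begin{enumerate}
\item[(P1)] The map $P$ is injective on every nonnegative subspace,
which therefore has dimension at most $p$. In particular, no positive
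vector is orthogonal to a $p$-dimensional nonnegative subspace.

\item[(P2)] A $p$-dimensional positive subspace $W$ is the graph of an
operator $K:V\to V^\perp$ with $\|K\|<1$, and
$$
(1-\|K\|^2)\,\|x\|^2\leq-2\la x,x\ra\quad\text{for all }x\in W^\perp .
$$

\item[(P3)] If $E$ is a closed subspace and $E\cap E^\perp=0$, then
$\Pi=E\oplus E^\perp$. If $E$ is isotropic, then $E^\perp/E$, with the
quotient topology, is a Pontryagin space of index $p-\dim E$.
\end{enumerate}

Let $U(\Pi)$ be the group of linear bijections that preserve
$\la\cdot\,,\cdot\ra$, and let $v_1,\ldots,v_p$ be an orthonormal
basis of $V$. By \eqref{norm}, every $g\in U(\Pi)$ satisfies
\begin{equation}\label{bound}
\|gx\|^2=2\sum_l|\la x,g^{-1}v_l\ra|^2-\la x,x\ra
\leq\Bigl(1+2\sum_l\|g^{-1}v_l\|^2\Bigr)\|x\|^2 .
\end{equation}
The same estimate shows that a form-preserving linear bijection of a
dense subspace containing $V$ extends to an element of $U(\Pi)$. We
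write $T^\dagger=JT^*J$ for the adjoint with respect to
$\la\cdot\,,\cdot\ra$. Since $g^{-1}=g^\dagger$, we have
$\|g^{-1}\|=\|g\|$. So the operator norm is locally bounded on
$U(\Pi)$ in the strong operator topology. With this topology $U(\Pi)$
and $PU(\Pi)=U(\Pi)/S^1$ are topological groups, and they are
metrizable when $\Pi$ is separable.

The $p$-dimensional positive subspaces form a Hermitian symmetric
space $X(\Pi)$. It is a complete CAT(0) space, on which $PU(\Pi)$
acts by isometries. When $\Pi$ is separable and infinite dimensional
we write $PU(p,\infty)$ for $PU(\Pi)$; if moreover $p=1$, then
$X(\Pi)=\mathbb H^\infty_\C$.

Write $g\in U(\Pi)$ as a block matrix for $\Pi=V\oplus V^\perp$, with
blocks
$$
a(g):V\to V,\qquad b(g):V^\perp\to V,\qquad c(g):V\to V^\perp .
$$
As $\|av\|^2-\|cv\|^2=\|v\|^2$ on $V$, the block $a$ is invertible and
$\|ca^{-1}\|<1$. Applying this to $g^\dagger$ gives $\|a^{-1}b\|<1$.

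The continuous paths $\{g_t\}_{t\in[0,1]}$ in $U(\Pi)$ with $g_0=1$
form a group under the pointwise product. Let $2\pi\,\tau(\{g_t\})$ be
the change of $\arg\det a(g_t)$ along the path, and define the
\textbf{rotation number}
$$
\rot(\{g_t\})=\lim_{n\to\infty}\frac{\tau(\{g_t^n\})}{n}.
$$
The following statement is classical in finite dimension \cite{gw}.

\begin{teor}\label{rotation}
The rotation number is a homogeneous quasimorphism of defect at most
$p/2$, invariant under homotopies with fixed endpoints. If all $g_t$
preserve a $p$-dimensional positive subspace $W$, then
$2\pi\rot(\{g_t\})$ is the change of $\arg\det(g_t|_W)$ along the path.
\end{teor}
\begin{proof}
We have $a(gh)=a(g)(1+S)a(h)$, where $S=a(g)^{-1}b(g)c(h)a(h)^{-1}$
has norm less than one. The eigenvalues of $1+S$ lie in the right
half-plane, so $\arg\det(1+S)$ changes by at most $p\pi/2$ along a
path starting at $S=0$. Hence $\tau$ has defect at most $p/4$. Its
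homogenization exists and has at most twice this defect. Homotopy
invariance is clear.

If $W$ is the graph of $K$ and $g_tW=W$, then
$$
\det(g_t|_W)=\det\bigl(a(g_t)+b(g_t)K\bigr)
=\det a(g_t)\,\det\bigl(1+a(g_t)^{-1}b(g_t)K\bigr).
$$
The argument of the last factor changes by at most $p\pi/2$, and this
error disappears under homogenization.
\end{proof}

The next theorem is needed only in Section \ref{applications}. The
minimal rank argument in its proof is the one familiar from Levitzki's
theorem on semigroups of nilpotent matrices.

\begin{teor}\label{invariant}
Let $\Gamma$ be a subgroup of $U(\Pi)$.
\begin{enumerate}
\item If every element of $\Gamma$ has spectral radius at most one,
then $\Gamma$ preserves a $p$-dimensional nonnegative subspace.
\item If $\Gamma$ is amenable as a discrete group and $\Pi$ is
separable, then $\Gamma$ preserves a finite dimensional subspace that
contains a $p$-dimensional nonnegative subspace.
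\end{enumerate}
\end{teor}
\begin{proof}
Both parts are proved by induction on $p$, the case $p=0$ being
trivial.

(1) If $\Gamma$ is bounded in norm, then it has a bounded orbit in
$X(\Pi)$ and fixes the circumcenter of that orbit. Otherwise, choose
$g_n\in\Gamma$ with $\|g_n\|\to\infty$. Let $\Pi'\supset\Pi$ be the
Hilbert space ultrapower of $\Pi$ along a free ultrafilter on
$\mathbb N$. It is a Pontryagin space with the same subspace $V$, and
$\Gamma$ acts on it with the same operator norms.

By \eqref{norm}, $g_n$ is a contraction on $\ker(Pg_n)$, which has
codimension $p$. Therefore the sequence $g_n/\|g_n\|$ defines an
operator $T$ on $\Pi'$ of norm one and of rank at most $p$. Its
adjoint $T^\dagger$ is defined by $g_n^{-1}/\|g_n\|$. Let $\mathcal S$
be the semigroup generated by $\Gamma$, $T$ and $T^\dagger$, and let
$\mathcal I\subset\mathcal S$ consist of the products with at least
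one factor $T$ or $T^\dagger$.

Every $A\in\mathcal I$ is nilpotent. Indeed, $A$ has finite rank and is
defined by a bounded sequence $A_n=\|g_n\|^{-m}h_n$, with $m\geq1$ and
$h_n\in\Gamma$, whose spectral radii tend to zero. Suppose that $A$ has
a nonzero eigenvalue. Surround it by a small circle that lies in the
resolvent set of $A$ and has $0$ in its exterior. For all $n$ in some
set of the ultrafilter, the resolvents of $A_n$ exist and are uniformly
bounded on this circle. So the Riesz projection of $A$ is defined by
the Riesz projections of the $A_n$. These vanish for large $n$, a
contradiction.

Let $A$ be a nonzero element of $\mathcal I$ of minimal rank, and let
$B\in\mathcal S$. If $ABA\neq0$, then $ABA$ has the same rank as $A$, so
the nilpotent operator $AB$ maps the range of $A$ onto itself. This is
impossible, and therefore
$$
ABA=0,\qquad A^\dagger BA^\dagger=0\qquad\text{for all }B\in\mathcal S .
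$$
If $A^\dagger hA=0$ for all $h\in\Gamma$, put $C=A$. Otherwise put
$C=A^\dagger h_0A\neq0$ with $h_0\in\Gamma$; then
$C^\dagger hC=A^\dagger(h_0^{-1}Ah)A^\dagger h_0A=0$. In both cases
$C\ne0$ and $C^\dagger hC=0$ for all $h\in\Gamma$. Thus the
$\Gamma$-translates of the range of $C$ span a nonzero invariant
isotropic subspace $E\subset\Pi'$.

The induction hypothesis applies to $E^\perp/E$. Taking a preimage, we
obtain an invariant $p$-dimensional nonnegative subspace
$W'\subset\Pi'$. The orthogonal complement of $\Pi$ in $\Pi'$ is
negative and invariant. Hence the projection $\Pi'\to\Pi$ commutes with
$\Gamma$, does not decrease $\la x,x\ra$ and does not change $Px$. It
maps $W'$ isomorphically onto the required subspace.

(2) The space $X(\Pi)$ has finite telescopic dimension, and the
stabilizer of a point at infinity preserves a nonzero isotropic
subspace \cite{duchesne}. By a theorem of Caprace and Lytchak
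\cite{cl}, an amenable group of isometries of a complete CAT(0) space
of finite telescopic dimension either fixes a point at infinity or
preserves a finite dimensional flat. In the first case we get an
invariant isotropic subspace $E\neq0$, and we apply the induction
hypothesis to $E^\perp/E$. In the second case, choose finitely many
points that affinely span the flat, and let $F\subset\Pi$ be the sum of
the corresponding subspaces. The flat lies in the complete totally
geodesic submanifold $X(F)$. So $F$ is the sum of all the subspaces in
the flat, and it is invariant.
\end{proof}

\section{Closed forms and the prequantum line bundle}

In this section we attach a Pontryagin space to a surface. The facts
on prequantization that we use are due to Kostant \cite{kostant}.

Let $(\Sigma,\w)$ be a closed connected symplectic surface of genus
$\mathsf g$. Rescaling $\w$ does not change the groups that we study,
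so we fix an integer $k\geq1$, the \textbf{level}, and assume that
$$
\int_\Sigma\w=k,\qquad p:=k+\mathsf g-1\geq1 .
$$
Let $L$ be a Hermitian line bundle with a unitary connection of
curvature $F=-2\pi i\w$. We denote by $\Omega^j$ the space of smooth
$L$-valued $j$-forms and by $\nabla:\Omega^j\to\Omega^{j+1}$ the
covariant exterior derivative, so that $\nabla\nabla f=Ff$. Set
$$
\cZ=\{\alpha\in\Omega^1:\nabla\alpha=0\},\qquad
\la\alpha,\beta\ra=i\int_\Sigma\alpha\wedge\bar\beta\quad
(\alpha,\beta\in\Omega^1).
$$
For $D\subset\Sigma$, let $\cZ(D)$ be the space of closed forms with
support in $D$. By Stokes' theorem
$\la\nabla f,\beta\ra=-i\int f\,\overline{\nabla\beta}$. Hence
\begin{equation}\label{stokes}
\la\nabla f,\alpha\ra=0,\qquad
\la\nabla f,\nabla f\ra=2\pi\int_\Sigma|f|^2\w
\qquad(f\in\Omega^0,\ \alpha\in\cZ).
\end{equation}

Choose a complex structure on $\Sigma$ compatible with $\w$, and let
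$V\subset\cZ$ be the space of holomorphic $L$-valued one-forms. The
form $\la\cdot\,,\cdot\ra$ is positive on forms of type $(1,0)$ and
negative on forms of type $(0,1)$, and the two types are orthogonal.
So $V$ is positive, and $\dim V=p$ by the Riemann--Roch theorem.

\begin{teor}\label{signature}
The orthogonal complement of $V$ in $\cZ$ is negative definite.
\end{teor}
\begin{proof}
Let $\alpha\in\cZ$ be orthogonal to $V$. The image of the elliptic
operator $\nabla^{1,0}$ on $\Omega^0$ consists of the $(1,0)$-forms
orthogonal to $V$. So $\alpha=\nabla f+\beta$ with $f\in\Omega^0$ and
$\beta$ of type $(0,1)$. By \eqref{stokes},
$\la\beta,\beta\ra=\la\alpha,\alpha\ra+\la\nabla f,\nabla f\ra$, that is,
$$
\la\alpha,\alpha\ra=\la\beta,\beta\ra-2\pi\int_\Sigma|f|^2\w .
$$
This is negative unless $\beta=0$ and $f=0$.
\end{proof}

Thus \eqref{norm} defines a Hilbert norm on $\cZ$. The completion $\Pi$
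is a separable Pontryagin space of index $p$.

Since $F$ vanishes nowhere, there is a differential operator
$$
R:\Omega^1\to\cZ,\qquad R\eta=\eta-\nabla\bigl(\nabla\eta/F\bigr).
$$
It is a form of Rumin's operator \cite{rumin} on the unit circle bundle
of $L$. It is the identity on $\cZ$, it vanishes on $\nabla\Omega^0$,
and it does not increase supports. By \eqref{stokes} we have
$\la R\eta,v\ra=\la\eta,v\ra$ for $v\in V$, and
$\la R\eta,R\eta\ra=\la\eta,\eta\ra-2\pi\int|\nabla\eta/F|^2\w$.
Therefore
\begin{equation}\label{sobolev}
\|R\eta\|\leq C\|\eta\|_{H^1},
\end{equation}
where the right hand side is a Sobolev norm.

Let $\cG$ be the group of unitary automorphisms of $L$ that preserve
the connection and cover a Hamiltonian diffeomorphism. It is a central
extension of $\Ham(\Sigma,\w)$ by $S^1$. It acts on $\cZ$ by
push-forward and preserves $\la\cdot\,,\cdot\ra$. We obtain
homomorphisms
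$$
\rho:\cG\to U(\Pi),\qquad \rho_k:\Ham(\Sigma,\w)\to PU(\Pi).
$$
The flow $\phi^t_H$ of a Hamiltonian $H$, with
$\iota_{X_{H_t}}\w=dH_t$, has a canonical lift $\hat\phi^t_H\in\cG$.
The push-forward by this lift is generated by the operator
$$
2\pi iH_t-\nabla\iota_{X_{H_t}}-\iota_{X_{H_t}}\nabla .
$$
Over an open set where $H$ is a constant $c$, the lift is
multiplication by $e^{2\pi ict}$. For $\gamma\in\cZ$, the generator
takes $\gamma$ to a closed form that differs from $2\pi iH_t\gamma$ by
an element of $\nabla\Omega^0$. So for autonomous $H$,
\begin{equation}\label{generator}
\frac{d}{dt}\Big|_{t=0}\rho(\hat\phi_H^t)\gamma=2\pi i\,R(H\gamma).
\end{equation}

The values of closed forms span every fiber of $T^*\Sigma\otimes L$.
Indeed, $\cZ\neq0$, the group $\cG$ is transitive on $\Sigma$, and the
stabilizer of a point acts irreducibly on the fiber. This has two
consequences for a nonempty open set $U$.

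\begin{enumerate}
\item[(Z1)] Every $\beta\in\cZ(U)$ is a finite sum of forms
$R(H\gamma)$, with $\gamma\in\cZ$ and $H$ a real function supported in
$U$. To see this, write $\beta=\sum H_j\gamma_j$ and apply $R$.
\item[(Z2)] $\cZ(U)\neq0$, because $R(H\gamma)=\gamma$ on any open set
where $H=1$. In particular $\Pi$ is infinite dimensional.
\end{enumerate}

The next theorem shows that the form $\la\cdot\,,\cdot\ra$ detects
area. By a disc we mean a smoothly embedded closed disc.

\begin{teor}\label{discs}
Let $D\subset\Sigma$ be a disc.
\begin{enumerate}
\item If $D$ has area less than one, then $\cZ$ has a $p$-dimensional
positive subspace consisting of forms that vanish on $D$.
Consequently, there is $C_D>0$ such that $\|x\|^2\leq-C_D\la x,x\ra$
for all $x$ in the closure of $\cZ(D)$.
\item If $D$ has area greater than one, then $\cZ(D)$ contains a
positive vector.
\end{enumerate}
\end{teor}
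\begin{proof}
A disc of area $c$ has polar coordinates $(x,\theta)\in[0,c]\times\R/\Z$
with $\w=dx\wedge d\theta$. Over it, $L$ has a unitary trivialization
with $\nabla=d-2\pi ix\,d\theta$. A form $\alpha=A\,dx+B\,d\theta$ is
closed if and only if $\partial_xB=(\partial_\theta-2\pi ix)A$. In terms
of Fourier coefficients with respect to $\theta$, this reads
$B_j'=2\pi i(j-x)A_j$. For a closed form and $x\notin\Z$ we get
\begin{equation}\label{density}
\int_0^1i(A\bar B-B\bar A)\,d\theta
=\frac1{2\pi}\sum_{j\in\Z}\frac{(|B_j|^2)'}{j-x}.
\end{equation}

(1) Take such coordinates on a disc of area $c<1$ that contains $D$ in
its interior. Let $\chi(x)$ be a smooth function with values in
$[0,1]$ that vanishes near $D$ and near $x=0$, and equals $1$ near
$x=c$. The operator $\partial_\theta-2\pi ix$ is invertible for
$0<x<1$. Given $\alpha\in\cZ$, let $\tilde\alpha$ be equal to $\alpha$
outside the larger disc and have the components
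$$
\tilde A=\chi A+\chi'\,(\partial_\theta-2\pi ix)^{-1}B,\qquad
\tilde B=\chi B
$$
inside it. Then $\tilde\alpha$ is smooth and closed, vanishes on $D$,
and depends linearly on $\alpha$.

Put $u_j=(1-\chi^2)|B_j|^2$. This function vanishes near $x=c$. As
$x\to0$, smoothness of $\alpha$ gives $A=O(x^{-1/2})$ and
$B=O(x^{1/2})$, and Stokes' theorem gives $B_0=O(x)$. So we may
integrate \eqref{density} term by term, and $u_j/(j-x)\to0$ as $x\to 0$
for every $j$. Integration by parts yields
$$
\la\alpha,\alpha\ra-\la\tilde\alpha,\tilde\alpha\ra
=\frac1{2\pi}\sum_j\int_0^c\frac{u_j'\,dx}{j-x}
=-\frac1{2\pi}\sum_j\int_0^c\frac{u_j\,dx}{(j-x)^2}\leq0 .
$$
Hence $\alpha\mapsto\tilde\alpha$ maps $V$ isomorphically onto a
positive subspace $W$ of forms vanishing on $D$. Since
$\cZ(D)\subset W^\perp$, the last assertion follows from (P2).

(2) Take the coordinates on $D$ itself. For an integer $j$ with
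$0<j<c$, let $b(x)\geq 0$ be a bump function supported near $j$, equal
to $1$ in a smaller neighborhood of $j$, and monotone on each side of
$j$. The form
\begin{equation}\label{circle}
\alpha_j=e^{2\pi ij\theta}\Bigl(\frac{b'(x)}{2\pi i(j-x)}\,dx+b(x)\,d\theta\Bigr)
\end{equation}
is smooth and closed. As $(b^2)'/(j-x)$ is nonnegative and not
identically zero, $\alpha_j$ is positive by \eqref{density}. We take
$j=1$.
\end{proof}

\section{Calabi quasimorphisms and rotation numbers}

In this section we show that the rotation number of $\rho$ has the
Calabi property.

A Hamiltonian $H:[0,1]\times\Sigma\to\R$ generates an element
$\phi_H\in\tHam(\Sigma,\w)$. We put
$$
\Cal(H)=\int_0^1\int_\Sigma H_t\,\w\,dt .
$$
As in Entov and Polterovich \cite{calabi}, a \textbf{Calabi
quasimorphism} is a quasimorphism $\mu$ such that
$\mu(\phi_H)=\Cal(H)$ whenever $H$ is supported in a Hamiltonian
displaceable open set.

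Let $\rot(H)$ be the rotation number of the path
$\rho(\hat\phi_H^t)$. Adding a function $c(t)$ to $H$ adds
$p\int_0^1c$ to $\rot(H)$ and $k\int_0^1c$ to $\Cal(H)$. So the number
$$
\mu_k(\phi_H):=\Cal(H)-\frac kp\rot(H)
$$
depends only on the path $\{\phi_H^t\}$.

\begin{teor}\label{quasi}
The function $\mu_k$ is a well defined homogeneous quasimorphism on
$\Ham(\Sigma,\w)$, of defect at most $k/2$. It satisfies
$\mu_k(\phi_H)=\Cal(H)$ whenever $H$ is supported in a disc of area less
than $\frac1k\int_\Sigma\w$. Moreover, $\mu_2$ is a Calabi
quasimorphism.
\end{teor}
\begin{proof}
We may compute $\mu_k$ with Hamiltonians of mean zero. These form a
Lie subalgebra of the Poisson algebra, which is invariant under
$\Ham(\Sigma,\w)$ and isomorphic to the Lie algebra of Hamiltonian
vector fields. Hence the corresponding lifts to $\cG$ respect products
of paths and homotopies with fixed endpoints. By Theorem
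\ref{rotation}, $\mu_k$ is a homogeneous quasimorphism on
$\tHam(\Sigma,\w)$ of defect at most $\frac kp\cdot\frac p2$. It
descends to $\Ham(\Sigma,\w)$ because the fundamental group of the
latter is finite.

Let $H$ be supported in a disc $D$ of area less than one. Then
$\hat\phi^t_H$ is the identity over the complement of $D$. So it fixes
every vector of the positive subspace given by Theorem \ref{discs}(1),
and $\rot(H)=0$ by Theorem \ref{rotation}.

Finally, let $k=2$ and let $H$ be supported in a displaceable open set.
Then $H$ is supported in a compact displaceable subsurface. Each
component of this subsurface lies in a disc of less than half the total
area (see e.g. Payette \cite[Appendix A]{payette}). Thus $\phi_H$ is a
product of commuting elements to which the previous paragraph applies,
and a homogeneous quasimorphism is additive on commuting elements.
\end{proof}

\begin{example}[Height functions on $S^2$]\label{height}
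Let $x:S^2\to[0,k]$ be the moment map of the rotation about an axis.
Let $H=h(x)$, where $h$ is constant near each of the points
$1,\ldots,k-1$. The forms $\alpha_1,\ldots,\alpha_{k-1}$ of
\eqref{circle}, taken with small supports, span a positive subspace of
dimension $p=k-1$. The operator $\rho(\hat\phi^t_H)$ multiplies
$\alpha_j$ by $e^{2\pi ih(j)t}$. Hence
$$
\mu_k(\phi_H)=\int_0^kh(x)\,dx-\frac{k}{k-1}\sum_{j=1}^{k-1}h(j).
$$
For $k=2$ this is the value of the Entov--Polterovich quasimorphism.
For larger $k$ it is the formula known for the Floer theoretic
quasimorphisms of equidistributed links (Cristofaro-Gardiner,
Humili\`ere, Mak, Seyfaddini and Smith \cite{links}, Polterovich and
Shelukhin \cite{ps}).
\end{example}

\begin{rk}
Cristofaro-Gardiner, Humili\`ere and Seyfaddini \cite{simplicity} used
periodic Floer homology to prove that the group of compactly supported
area-preserving homeomorphisms of the open disc is not simple. This
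also follows from Theorem \ref{quasi}. By Le Roux \cite{leroux},
simplicity would give an integer $m$ such that every area-preserving
diffeomorphism of the plane supported in a disc is a product of $m$
such diffeomorphisms supported in discs of half the area. Apply this to
$\phi_H$, where $H=h(x)$ is supported in a disc of area $3/2$ and $h$
is constant near $x=1$. After changing the area form away from the
$m+1$ discs, we can place all of them in one disc inside a sphere of
area $k=m+2$. The Calabi invariant is a homomorphism on the group of
that disc, and it agrees with $\mu_k$ on the $m$ factors. Example
\ref{height} then gives $|h(1)|\leq m(k-1)/2$, although $h(1)$ is
arbitrary.
\end{rk}

\begin{rk}
The definition of a Calabi quasimorphism in \cite{castro} includes a
further stability inequality with respect to Hofer's metric. We make
no claim that $\mu_2$ satisfies it, or that $\mu_2$ agrees with the
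Entov--Polterovich quasimorphism on all of $\Ham(S^2,\w)$. Our method
also says nothing about coadjoint orbits of higher dimension, since
Theorem \ref{signature} is special to surfaces.
\end{rk}

\section{The action of Hamiltonian homeomorphisms}

In this section we extend $\rho_k$ to the closure $\bHam(\Sigma,\w)$ of
$\Ham(\Sigma,\w)$ in the group of homeomorphisms of $\Sigma$, with the
uniform topology. For the sphere, this closure is the group of all
orientation- and area-preserving homeomorphisms (see e.g. Sikorav
\cite{sikorav}).

We call a bounded operator $T$ on $\Pi$ \textbf{local} if
$\la T\alpha,\beta\ra=0$ for all $\alpha,\beta\in\cZ$ with disjoint
supports.

\begin{teor}\label{local}
Every local operator is a scalar.
\end{teor}
\begin{proof}
Consider the sesquilinear form $\la TR\eta,R\eta'\ra$ on $\Omega^1$. By
\eqref{sobolev} it is bounded by $C\|\eta\|_{H^1}\|\eta'\|_{H^1}$, and it
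vanishes when $\eta$ and $\eta'$ have disjoint supports. Its Schwartz
kernel is thus supported on the diagonal, so
$$
\la TR\eta,R\eta'\ra=\la A\eta,\eta'\ra
$$
for a differential operator $A$ whose coefficients are distributions
(see e.g. H\"ormander \cite[Theorem 2.3.5]{hormander}). Multiply $\eta$
and $\eta'$ by $e^{is\ell}$, where $\ell$ is a linear function in a
chart, and let $s\to\infty$. The bound is $O(s^2)$, so $A$ has order at
most two. As $R\nabla=0$, we also have
$$
A\nabla=0\ \text{ on }\Omega^0,\qquad\nabla A=0\ \text{ on }\Omega^1 .
$$

We need an algebraic observation. Let $\sigma(\xi)$ be an endomorphism
of $\C^2$, homogeneous polynomial of degree $N$ in $\xi\in\C^2$, such
that
\begin{equation}\label{symbol}
\sigma(\xi)\xi=0,\qquad \xi\wedge\sigma(\xi)\eta=0\quad\text{for all }\xi,\eta .
\end{equation}
Then $\sigma(\xi)\eta=q(\xi)\det(\xi,\eta)\,\xi$ for a rational function
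$q$ of degree $N-2$. Both $q\xi_1^2$ and $q\xi_2^2$ are polynomials, so
$q$ is a polynomial. Thus $q$ is constant if $N=2$, and $q=0$ if $N=1$.
The conditions \eqref{symbol} are linear in the coefficients of
$\sigma$, so the conclusion also holds when these coefficients are
distributions.

The second order symbol of $A$ satisfies \eqref{symbol}. Hence there is
a scalar distribution $m$ on $\Sigma$ such that the operator
$$
A_1\eta=A\eta+\nabla\bigl(m\,\nabla\eta/F\bigr)
$$
has order at most one. This operator satisfies
$$
A_1\nabla f=\nabla(mf),\qquad \nabla A_1\eta=m\nabla\eta .
$$
The right hand sides have order at most one. So the first order symbol
of $A_1$ satisfies \eqref{symbol}, and it vanishes. Now $A_1$ has order
zero, and the identity $A_1\nabla f=m\nabla f+f\,dm$ gives $A_1=m$ and
$dm=0$. Therefore $m$ is a constant, $A=mR$ and $T=m$.
\end{proof}

We can now prove the main result of the paper.

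\begin{teor}\label{main}
Let $(\Sigma,\w)$ be a closed connected symplectic surface of genus
$\mathsf g$, and let $k\geq1$ be an integer with
$p=k+\mathsf g-1\geq1$. Then $\rho_k$ extends to a continuous injective
homomorphism
$$
\rho_k:\bHam(\Sigma,\w)\to PU(p,\infty),
$$
and no closed subspace of $\Pi$ other than $0$ and $\Pi$ is invariant.

In particular, the group of orientation- and area-preserving
homeomorphisms of $S^2$ acts continuously and faithfully by holomorphic
isometries on $\mathbb H^\infty_\C$, with unbounded orbits and with no
fixed point at infinity.
\end{teor}
\begin{proof}
\textit{Step 1: boundedness near the identity.} Choose a finite
partition of unity $\{\chi_i\}$, with $\chi_i$ supported in the interior
of a disc $D_i$ of area less than one. The basis vectors of $V$
decompose as
$$
v_l=\sum_i\alpha_{il},\qquad\alpha_{il}=R(\chi_iv_l).
$$
Let $\hat g\in\cG$ cover a diffeomorphism $g$ so close to the identity
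that $g(\supp\chi_i)\subset D_i$ for all $i$. Then
$\rho(\hat g)\alpha_{il}\in\cZ(D_i)$, and by Theorem \ref{discs}(1)
$$
\|\rho(\hat g)\alpha_{il}\|^2
\leq-C_{D_i}\la\rho(\hat g)\alpha_{il},\rho(\hat g)\alpha_{il}\ra
=-C_{D_i}\la\alpha_{il},\alpha_{il}\ra .
$$
So the vectors $\rho(\hat g)v_l$ are bounded independently of $\hat g$.
By \eqref{bound}, so is $\|\rho(\hat g)^{-1}\|=\|\rho(\hat g)\|$.

\smallskip
\textit{Step 2: continuity at the identity.} Let
$g_n\in\Ham(\Sigma,\w)$ converge uniformly to the identity. Choose
representatives $U_n\in U(\Pi)$ of $\rho_k(g_n)$ with
$\la U_nv_1,v_1\ra\geq0$. They are bounded by Step 1. Let $T$ be the
limit of a weakly convergent subsequence. If $\alpha$ and $\beta$ have
disjoint supports, then so do $U_n\alpha$ and $\beta$ for large $n$.
Thus $T$ is local, and by Theorem \ref{local} it is a scalar
$\lambda\geq0$.

Since $\|PU_nv_1\|\geq1$ and $V$ is finite dimensional, $\lambda\geq1$.
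On the other hand, by (Z2) there is a nonzero closed form $\alpha$
supported in the interior of $D_1$. For large $n$, both $\alpha$ and
$U_n\alpha$ lie in the negative definite space $\cZ(D_1)$. The
Cauchy--Schwarz inequality there gives
$|\la U_n\alpha,\alpha\ra|\leq|\la\alpha,\alpha\ra|$, so $\lambda\leq1$.

Hence $U_n\to1$ weakly. The convergence is strong, because by
\eqref{norm}
$$
\|U_nx-x\|^2=2\|P(U_nx-x)\|^2-2\la x,x\ra+2\operatorname{Re}\la U_nx,x\ra\to0 .
$$

\smallskip
\textit{Step 3: extension.} Let $g_n\in\Ham(\Sigma,\w)$ converge to
$g\in\bHam(\Sigma,\w)$, and let $U_n$ represent $\rho_k(g_n)$. As
$m,n\to\infty$, the maps $g_m^{-1}g_n$ converge to the identity. By
Step 1 the $U_n$ are bounded. By Step 2 there are
$\lambda_{mn}\in S^1$ such that
$$
\|\lambda_{mn}U_nx-U_mx\|\to0\quad\text{for all }x\in\Pi .
$$
Pass to a subsequence that converges weakly to an operator $U$. Then
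$U\neq0$, since $\|PU_nv_1\|\geq1$. Pairing the last formula with a
vector $y$, where $\la Ux,y\ra\neq0$, we find $\lambda_{mn}\to1$. So
$U_n\to U$ strongly. The same argument applied to $g_n^{-1}$ shows that
$U_n^{-1}\to U^\dagger$ strongly, and hence $U\in U(\Pi)$.

By Step 2, the image under $\rho_k$ of any other sequence in
$\Ham(\Sigma,\w)$ converging to $g$ also converges to the class of $U$.
We define $\rho_k(g)$ to be this class. The resulting map is a
homomorphism, and it is continuous by a diagonal argument. Passing to
the limit, we also see that any representative $U$ of $\rho_k(g)$
satisfies
\begin{equation}\label{supports}
\la U\alpha,\beta\ra=0\quad\text{if }\alpha,\beta\in\cZ\text{ and }
g(\supp\alpha)\cap\supp\beta=\emptyset .
\end{equation}

\smallskip
\textit{Step 4: injectivity.} A homeomorphism $g\neq1$ displaces some
disc $D$ of area less than one. For $0\neq\alpha\in\cZ(D)$ we have
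$\la\alpha,\alpha\ra<0$, while $\la U\alpha,\alpha\ra=0$ by
\eqref{supports}. So $U$ is not a scalar.

\smallskip
\textit{Step 5: irreducibility.} By \eqref{generator} and (Z1), we have
the following for an open set $O\subset\Sigma$:
\begin{itemize}
\item[$(*)$] if $w\in\Pi$ is fixed by $\rho(\hat\phi^t_H)$ for all $t$
and all $H$ supported in $O$, then $w$ is orthogonal to $\cZ(O)$.
\end{itemize}
Let $E$ be a closed invariant subspace. Then $E_0=E\cap E^\perp$ is
invariant and isotropic. If $H$ is supported in the interior of $D_i$,
the operator $\rho(\hat\phi^t_H)-1$ maps $\cZ$ into $\cZ(D_i)$. So it
maps $E_0$ into the intersection of $E_0$ with the closure of
$\cZ(D_i)$, which is zero by Theorem \ref{discs}(1). By $(*)$, the space
$E_0$ is orthogonal to every $\alpha=\sum_iR(\chi_i\alpha)\in\cZ$. Thus
$E_0=0$.

By (P3) there is a bounded projection $T$ onto $E$ along $E^\perp$, and
it commutes with $\rho(\cG)$. For $\alpha\in\cZ$, the vector $T\alpha$
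is fixed by $\rho(\hat\phi^t_H)$ whenever $H$ is supported in the
complement of $\supp\alpha$. So $T$ is local by $(*)$, and $E=0$ or
$E=\Pi$ by Theorem \ref{local}.

For the last assertion take $\Sigma=S^2$ and $k=2$, so that $p=1$. A
bounded orbit or a fixed point at infinity would give an invariant line
in $\Pi$.
\end{proof}

\section{The Burnside problem for the sphere}\label{applications}

In this section we combine Theorems \ref{invariant} and \ref{main} to
produce finite dimensional representations of groups of
area-preserving homeomorphisms. A group is \textbf{periodic} if each of
its elements has finite order.

\begin{teor}\label{burnside}
Every periodic group of orientation- and area-preserving homeomorphisms
of $S^2$ is isomorphic to a subgroup of $SO(3)$. Every finitely
generated periodic group of area-preserving homeomorphisms of $S^2$ is
finite.
\end{teor}
\begin{proof}
We first check that an element $g\in\bHam(S^2,\w)$ of finite order $n>1$
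is conjugate in this group to a rotation. By Ker\'ekj\'art\'o's theorem
(see Constantin and Kolev \cite{ck}), $g=hrh^{-1}$ for a rotation $r$ of
order $n$ and a homeomorphism $h$, which we may take orientation
preserving. The measures $\w$ and $\nu=h^{-1}_*\w$ are $r$-invariant.
Their images on the quotient sphere $S^2/\la r\ra$ have the same mass,
no atoms and full support. By the Oxtoby--Ulam theorem \cite{ou}, an
orientation preserving homeomorphism of the quotient takes the first
image to the second. After composing it with a measure preserving one,
we may assume that it fixes the two branch points. It then lifts to a
homeomorphism $f$ of $S^2$ that commutes with $r$ and satisfies
$f_*\w=\nu$. So $hf$ preserves area and $g=(hf)r(hf)^{-1}$.

Now take the level $k=3$, so that $p=2$. We claim that $\rho_3(g)$ does
not act as a scalar on any two-dimensional nonnegative subspace $W$.
This claim is invariant under conjugation, so we may assume that $g=r$.
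Use the round complex structure to define $V$. Then
$V\cong H^0(\mathbb{CP}^1,\mathcal O(1))$ is invariant under rotations,
and $SO(3)$ acts on it by its standard faithful projective
representation. So a representative $U$ of $\rho_3(r)$ is unitary and
has two distinct eigenvalues on $V$. If $U$ acted on $W$ as a scalar
$\lambda$, then an eigenvector in $V$ with eigenvalue different from
$\lambda$ would be a positive vector orthogonal to $W$. This
contradicts (P1).

Let $\Gamma\subset\bHam(S^2,\w)$ be periodic, and let $\hat\Gamma$ be the
preimage of $\rho_3(\Gamma)$ in $U(\Pi)$. Each element of $\hat\Gamma$
has a power in $S^1$, so its spectral radius is one. By Theorem
\ref{invariant}(1), $\hat\Gamma$ preserves a two-dimensional nonnegative
subspace $W$. By the claim, the resulting homomorphism
$$
\Gamma\to PGL(W)\cong PGL_2(\C)\subset GL_3(\C)
$$
is injective. By Schur's theorems, a periodic subgroup of $GL_3(\C)$ is
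conjugate to a group of unitary matrices, and it is finite if it is
finitely generated (see e.g. Curtis and Reiner \cite[\S36]{cr}). Hence
the image of $\Gamma$ has compact closure in $PGL_2(\C)$, and it is
conjugate into $PU(2)\cong SO(3)$. The second statement follows by
passing to the orientation preserving subgroup, which has index at most
two.
\end{proof}

By letting the level tend to infinity, we can also detect elements of
infinite order.

\begin{teor}\label{amenable}
For any closed connected symplectic surface $(\Sigma,\w)$, every
finitely generated amenable subgroup of $\bHam(\Sigma,\w)$ is residually
finite.
\end{teor}
\begin{proof}
Let $\Gamma$ be such a subgroup and let $1\neq g\in\Gamma$. Choose a disc
$D$ with $g(D)\cap D=\emptyset$, and a level $k\geq2$ so large that $D$
has area greater than one when the total area is $k$. By Theorem
\ref{discs}(2) there is a positive vector $v\in\cZ(D)$. If $U$
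represents $\rho_k(g)$, then $\la Uv,v\ra=0$ by \eqref{supports}.

The preimage of $\rho_k(\Gamma)$ in $U(\Pi)$ is a central extension of
$\Gamma$, so it is amenable. By Theorem \ref{invariant}(2) it preserves
a finite dimensional subspace $E$ that contains a $p$-dimensional
nonnegative subspace. Suppose that $U$ acts on $E$ as a scalar
$\lambda$. Then $u=Uv-\bar\lambda^{-1}v$ is orthogonal to $E$, and
$$
\la u,u\ra=(1+|\lambda|^{-2})\la v,v\ra>0 ,
$$
which contradicts (P1). So $g$ has nontrivial image under the
homomorphism $\Gamma\to PGL(E)$. Finitely generated linear groups are
residually finite by Mal'cev's theorem \cite{malcev}. Hence $g$ has
nontrivial image in a finite quotient of $\Gamma$.
\end{proof}

\end{document}
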